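\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\rec}{\operatorname{rec}}
\newcommand{\cc}{\operatorname{c}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\hdeg}{\widehat{\deg}}
\newcommand{\hc}{\widehat{c}_{1}}
\newcommand{\db}{\bar\partial}
\def\ov#1{{\overline{#1}}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
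\newtheorem{rem}[equation]{Remark}
\newtheorem{exmpl}[equation]{Example}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}

\begin{document}

\title[Toric schemes and the standard conjectures]{When does a toric
scheme satisfy the arithmetic standard conjectures?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmetic hard Lefschetz and Hodge index conjectures of
Gillet and Soul\'e, in every codimension, for all regular projective
toric schemes over the integers of a number field and all nef toric
polarizations. We prove them also for tropical compactifications of
complements of hyperplane arrangements. Bad reduction is allowed, the
metrics are not rescaled, and the results hold for products of
different polarizations.
\end{abstract}
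\maketitle

\section{Introduction}

Proper toric schemes over a discrete valuation ring correspond to
complete polyhedral complexes, as Burgos Gil and Sombra \cite{BS}
deduced from the classification in \cite{KKMS}. This correspondence is
one of the foundations of the Arakelov geometry of toric varieties, in
which heights and the positivity of divisors are now well understood
\cite{BPS,BMPS}. The present paper is about positivity for cycles of
arbitrary codimension.

Let $\cX$ be a regular projective arithmetic variety of relative
dimension $n$, and let $\ell$ be the first Chern class of a hermitian
line bundle $\ov L$ on $\cX$. The arithmetic standard conjectures
\cite{GS94} predict that, for $2p\le n+1$, the map
\[
 \ell^{\,n+1-2p}\colon \widehat{\CH}{}^{p}(\cX)_{\R}\longrightarrow
 \widehat{\CH}{}^{n+1-p}(\cX)_{\R}
\]
is bijective, and that $(-1)^{p}\,\hdeg(x^{2}\ell^{\,n+1-2p})>0$ for
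every $x\ne0$ of codimension $p$ with $\ell^{\,n+2-2p}x=0$. Gillet and
Soul\'e asked this for a suitable metric on a given ample line bundle.
The analogy with geometry leads one to expect it for every
arithmetically ample $\ov L$.

In codimension one, the Hodge index inequality holds in this strong
form, by theorems of Faltings, Hriljac and Moriwaki; see \cite{Mor}.
In all codimensions, the conjectures were proved by K\"unnemann for
projective spaces \cite{Kun95}, and by Kresch and Tamvakis for the
Grassmannians $G(2,N)$ with their invariant metric \cite{KT}.
K\"unnemann and Maillot \cite{KM} proved them for cellular schemes
after multiplying the norm by a sufficiently small constant. For the
relation with the conjectures of Grothendieck and Beilinson, see
\cite{Kun95,Kun98,Zha20}.

Rescaling the norm adds a constant to all heights. The conjectures are
false when this constant is very negative (Example~\ref{ex:scale}).
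For a cellular scheme and a very positive constant, they reduce to
statements about the fibres. The global problem is to prove that they
already hold when the heights are nonnegative.

We solve this problem for toric schemes (Theorem~\ref{thm:toric}).
\emph{Both conjectures hold on every regular projective toric scheme of
positive relative dimension, for every ample $\ov L$ whose curvature is
an invariant K\"ahler form and for which the fixed points have
nonnegative height.} The condition on heights holds whenever $\ov L$ is
nef or arithmetically ample. We prove the same result for tropical
compactifications of complements of hyperplane arrangements over number
fields (Theorem~\ref{thm:linear}). These are arithmetic counterparts of
the Hodge--Riemann relations for simple polytopes \cite{McM} and for
matroids \cite{AHK}. Both theorems concern the full arithmetic Chow
groups, with no invariance condition on the Green currents, and the
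power of $\ell$ may be replaced by a product of different classes. As
an application, we bound from below the heights of primitive classes
(Corollary~\ref{cor:height}). As far as we know, these results are new
even for the canonical models of smooth toric varieties with
Fubini--Study metrics.

Both theorems come from a general criterion (Theorem~\ref{thm:main}).
Its local part extends, to products of classes and to non-reduced
fibres, the analysis of K\"unnemann \cite{Kun95,Kun98} and of Bloch,
Gillet and Soul\'e \cite{BlGS}. At the infinite places we use an idea of
Dinh and Nguy\^en \cite{DN}. The global part adapts the induction of
McMullen \cite{McM}, who derives hard Lefschetz from the
Hodge--Riemann relations on the facets of a polytope. As in Moriwaki's
proof in codimension one, we lower the dimension with a small section.
We need the components of its divisor to be of the same kind as $\cX$.
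For this reason our results cover only some of the non-invariant ample
metrics (Remark~\ref{rem:metrics}).

\section{Preliminaries on arithmetic Chow rings}

Let $K$ be a number field and $S=\Spec(\cO_{K})$. For a finite place
$v$, let $k_{v}$ be the residue field and $q_{v}$ its cardinality. An
\emph{arithmetic variety} is a regular integral scheme $\cX$, projective
and flat over $S$, with geometrically connected generic fibre $X$. We
put $n=\dim X$, and $X(\C)$ is the disjoint union of the manifolds
$X_{\iota}(\C)$ over the embeddings $\iota\colon K\to\C$. All Chow
groups have real coefficients.

Let $\cA^{p,q}$ be the space of smooth $(p,q)$-forms on $X(\C)$. Let
$\cA^{p}$ be the space of real $(p,p)$-forms on which the conjugation of
$X(\C)$ acts by $(-1)^{p}$, and put $dd^{c}=\frac{i}{2\pi}\partial\db$.
We write
\[
 A=\bigoplus_{p=0}^{n+1}A^{p},\qquad A^{p}=\widehat{\CH}{}^{p}(\cX)_{\R},
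\]
for the arithmetic Chow ring with real coefficients. We recall some
facts from \cite{GS90,GS94} and \cite[\S2]{BoGS}. There is an exact
sequence of real vector spaces
\[
 \cA^{p-1}\overset{a}{\longrightarrow}A^{p}\longrightarrow
 \CH^{p}(\cX)\longrightarrow0,
\]
and $a$ vanishes on the forms in $\im\partial+\im\db$. There is a ring
homomorphism $\omega$ that sends $x\in A^{p}$ to a closed form in
$\cA^{p}$ representing the class of the underlying cycle. One has
$\omega(a(\eta))=dd^{c}\eta$ and $a(\eta)x=a(\eta\wedge\omega(x))$. The
degree $\hdeg\colon A^{n+1}\to\R$ sends $a(\eta)$ to
$\frac12\int\eta$.

Suppose that $\ell\in A^{1}$ is the class of a pair $(\sum a_{D}D,g)$,
where the $D$ are regular prime divisors and $g$ is a Green function.
Then, for $y\in A^{n}$,
\begin{equation}\label{eq:ind}
 \hdeg(\ell y)=\sum_{D}a_{D}\,\hdeg(y|_{D})
 +\frac12\int_{X(\C)}g\,\omega(y).
\end{equation}
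If $D$ lies over $v$, then $\hdeg(y|_{D})$ means $\log q_{v}$ times the
degree of $y|_{D}$ over $k_{v}$.

By the finiteness of the class group and Dirichlet's unit theorem, the
degree identifies $\widehat{\CH}{}^{1}(S)_{\R}$ with $\R$. Let
$\varepsilon\in A^{1}$ be the pullback of the class of degree one. It is
the image under $a$ of a positive constant, and $a(c)\in\R\varepsilon$
for every locally constant $c\in\cA^{0}$. Moreover,
\begin{equation}\label{eq:eps}
 \varepsilon^{2}=0,\qquad (\cX_{v},0)=(\log q_{v})\,\varepsilon,\qquad
 \hdeg(\varepsilon y)=\deg(y|_{X})\quad\text{for }y\in A^{n}.
\end{equation}

A \emph{polarization} of $\cX$ is a class $\hc(\ov L)$, where $L$ is
ample and the metric is smooth with K\"ahler curvature form. If $\ell$
is a polarization, then so is $\ell+t\varepsilon$ for every $t\in\R$:
it is obtained by rescaling the metric.

\begin{defn}\label{def:KP}
Let $R$ be a commutative graded $\R$-algebra and $\cK\subset R^{1}$ a
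non-empty set. Let $M=\bigoplus_{p=0}^{d}M^{p}$ be a graded $R$-module,
with a symmetric pairing $M^{p}\times M^{d-p}\to\R$ for which $R$ acts
by self-adjoint operators. We say that $M$ has the \emph{K\"ahler
package in degree $d$} for $\cK$ if the following holds whenever
$k=d-2p\ge0$, $\ell_{0},\dots,\ell_{k}\in\cK$ and
$\Omega=\ell_{1}\cdots\ell_{k}$.
\begin{enumerate}
\item[(HL)] The map $\Omega\colon M^{p}\to M^{d-p}$ is bijective.
\item[(HR)] If $x\in M^{p}$ is \emph{primitive}, that is
 $\ell_{0}\Omega x=0$, and $x\neq0$, then
 $(-1)^{p}\langle x,\Omega x\rangle>0$.
\end{enumerate}
\end{defn}

The module $M$ may have infinite dimension. Condition (HL) for
$\ell_{0}^{2}\Omega$ gives a decomposition
\begin{equation}\label{eq:lef}
 M^{p}=\ker(\ell_{0}\Omega)\oplus\ell_{0}M^{p-1},
\end{equation}
which is orthogonal for $\langle x,\Omega y\rangle$. By induction on
$p$, the K\"ahler package therefore implies that the pairing is
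nondegenerate. The arithmetic standard conjectures for $\ell$ say that
$A$, with the pairing $\hdeg(xy)$, has the K\"ahler package in degree
$n+1$ for $\{\ell\}$.

\begin{thm}[\cite{Tim} for (1), \cite{DN,Cat} for (2)]\label{thm:mixed}
\leavevmode
\begin{enumerate}
\item Let $k=n-p-q\ge0$, let $\omega_{0},\dots,\omega_{k}$ be positive
 definite $(1,1)$-forms on the vector space $\C^{n}$, and put
 $\Omega=\omega_{1}\wedge\dots\wedge\omega_{k}$. Multiplication by
 $\Omega$ is a bijection from $(p,q)$-forms to $(n-q,n-p)$-forms. If
 $\alpha\ne0$ has type $(p,q)$ and
 $\omega_{0}\wedge\Omega\wedge\alpha=0$, then
 \[
  i^{p-q}(-1)^{(p+q)(p+q-1)/2}\,\alpha\wedge\ov\alpha\wedge\Omega>0.
 \]
\item For a compact K\"ahler manifold $Y$, the ring
 $\bigoplus_{p}H^{p,p}(Y,\R)$ has the K\"ahler package in degree
 $\dim Y$ for the set of K\"ahler classes.
\end{enumerate}
\end{thm}

\section{Strata and positivity}

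Being a polarization is a condition on the fibres of $\cX$, and it does
not imply the conjectures.

\begin{exmpl}\label{ex:scale}
For any polarization $\ell$, equation \eqref{eq:eps} gives
\[
 \hdeg\big((\ell+t\varepsilon)^{n+1}\big)
 =\hdeg(\ell^{\,n+1})+(n+1)\,t\deg(\ell^{\,n}|_{X}).
\]
Hence (HR) fails for $\ell+t\varepsilon$ when $t\ll0$, already for
$p=0$.
\end{exmpl}

The global hypothesis that we need is the third condition of the next
definition.

\begin{defn}\label{def:strata}
Let $\cK$ be a non-empty set of polarizations of $\cX$. A \emph{system
of strata} for $(\cX,\cK)$ is a set $\cS$ of closed subschemes of $\cX$,
containing $\cX$, such that every $\cY\in\cS$ is an arithmetic variety
with the following properties.
\begin{enumerate}
\item\label{it:gen} For every $\iota\colon K\to\C$, the cycle map
 $\CH(\cY_{K})\to H^{*}(\cY_{\iota}(\C),\R)$ is bijective.
\item\label{it:fib} The support of each fibre $\cY_{v}$ is a simple
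 normal crossings divisor. For every non-empty intersection $V$ of its
 components, $\CH(V)$ is finite-dimensional and has the K\"ahler package
 in degree $\dim V$ for $\cK$.
\item\label{it:eff} For every $\ell\in\cK$, the class $\ell|_{\cY}$ is
 represented by a pair $(D,g)$, where $g\ge0$ and $D$ is an effective
 real divisor whose horizontal components belong to $\cS$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
Let $\cX$ be an arithmetic variety with $n\ge1$. If $(\cX,\cK)$ has a
system of strata, then $\widehat{\CH}(\cX)_{\R}$ has the K\"ahler
package in degree $n+1$ for $\cK$.
\end{thm}

We keep these hypotheses in the rest of the section. The proof rests on
three lemmas, which describe the classes that vanish on the generic
fibre. We begin with the infinite places. Put
$B_{\infty}^{p}=dd^{c}\cA^{p-1}$. The ring $A$ acts on $B_{\infty}$
through $\omega$, and we use the pairing
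$\langle dd^{c}\eta,\alpha\rangle=\frac12\int\eta\wedge\alpha$.

\begin{lem}\label{lem:arch}
The module $B_{\infty}$ has the K\"ahler package in degree $n+1$ for
$\cK$.
\end{lem}

\begin{proof}
Put $\cE^{p,q}=\partial\db\cA^{p-1,q-1}$, and let $\Omega$ be a product
of $n+1-p-q\ge0$ K\"ahler forms. We claim that
\begin{equation}\label{eq:exact}
 \Omega\colon\cE^{p,q}\longrightarrow\cE^{n+1-q,n+1-p}
 \quad\text{is bijective.}
\end{equation}
We may assume that $p,q\ge1$ and that $\Omega=\omega_{1}\wedge\Omega'$
has at least one factor. If $\alpha\in\cE^{p,q}$, then
$\int\alpha\wedge\ov\alpha\wedge\Omega'=0$ by Stokes' theorem. If also
$\Omega\wedge\alpha=0$, then Theorem~\ref{thm:mixed}(1), applied at each
point, gives $\alpha=0$. So the map is injective.

For surjectivity, consider the operators
\[
 F=\Omega\wedge\partial\db\colon\cA^{p-1,q-1}\to\cA^{n+1-q,n+1-p},
 \qquad G=d|_{\cA^{n+1-q,n+1-p}}.
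\]
They satisfy $GF=0$, and the sequence of their symbols is exact in the
middle. Indeed, let $\xi\ne0$ be a $(1,0)$-covector. A form killed by
$\xi$ and $\ov\xi$ can be written as $\xi\wedge\ov\xi\wedge\theta'$, and
it depends only on the restriction of $\theta'$ to $\ker\xi$. This
restriction has type $(n-q,n-p)$, so it is a multiple of $\Omega$ by
Theorem~\ref{thm:mixed}(1) in dimension $n-1$. Hence
$FF^{*}+(G^{*}G)^{2}$ is elliptic, and every element of $\ker G$ is the
sum of an element of $\im F$ and a smooth element of $\ker F^{*}$.

It remains to see that each $\theta\in\cE^{n+1-q,n+1-p}$ is orthogonal
to each smooth $h\in\ker F^{*}$. The form $\eta=*\ov h$ has type
$(q-1,p-1)$ and satisfies $\Omega\wedge\partial\db\eta=0$. By
injectivity $\partial\db\eta=0$, and so $\int\theta\wedge\eta=0$. This
proves \eqref{eq:exact}. The case $p=q$ gives (HL), because the map is
compatible with the conjugation of forms and with that of $X(\C)$.

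Now let $\eta\in\cA^{p-1}$, let $\Omega$ have $n+1-2p$ factors, and
suppose that $\omega_{0}\wedge\Omega\wedge dd^{c}\eta=0$. The form
$\omega_{0}\wedge\Omega\wedge\db\eta$ is $\db$-exact and
$\partial$-closed, hence $\partial\db$-exact. By \eqref{eq:exact} there
is $e\in\cE^{p-1,p}$ such that $\beta=\db\eta-e$ satisfies
$\omega_{0}\wedge\Omega\wedge\beta=0$. By Stokes' theorem,
\[
 (-1)^{p}\!\int\eta\wedge dd^{c}\eta\wedge\Omega
 =\frac{(-1)^{p}i}{2\pi}\int\db\eta\wedge\partial\eta\wedge\Omega
 =\frac{(-1)^{p}i}{2\pi}\int\beta\wedge\ov\beta\wedge\Omega .
\]
By Theorem~\ref{thm:mixed}(1), this is positive unless $\beta=0$. In that
case $\partial\db\eta=\partial\beta=0$. This proves (HR).
\end{proof}

Next, fix a finite place $v$ and write $\cX_{v}=\sum m_{i}V_{i}$. For a
set of indices $I$, put $V_{I}=\bigcap_{i\in I}V_{i}$ and
$m_{I}=\prod_{i\in I}m_{i}$. For $j\ge1$, the module
\[
 C_{j}=\bigoplus_{\#I=j}\CH(V_{I}),\qquad
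 \langle b,b'\rangle=\sum_{I}m_{I}\deg(b_{I}b'_{I}),
\]
has the K\"ahler package in degree $n+1-j$. Let
$\rho\colon C_{j}\to C_{j+1}$ be the alternating sum of the restriction
maps. Its adjoint $\gamma\colon C_{j+1}\to C_{j}$ raises degrees by one.
It is the alternating sum of the push-forwards from $V_{I\cup\{i\}}$ to
$V_{I}$, each multiplied by $m_{i}$. Likewise, let
$\rho_{0}\colon A\to C_{1}$ be the restriction, and define
$\gamma_{0}\colon C_{1}\to A$ by $\gamma_{0}(b)=(\sum m_{i}b_{i},0)$.

These maps are $A$-linear, and $\rho^{2}$, $\gamma^{2}$, $\rho\rho_{0}$
and $\gamma_{0}\gamma$ vanish. Furthermore,
\begin{equation}\label{eq:anti}
 \gamma\rho+\rho_{0}\gamma_{0}=0\ \text{ on }C_{1},\qquad
 \gamma\rho+\rho\gamma=0\ \text{ on }C_{2}.
\end{equation}
Indeed, the off-diagonal terms cancel by transversality. The diagonal
terms add up to multiplication by $\sum m_{i}V_{i}$, which is principal
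near $\cX_{v}$. By the projection formula and \eqref{eq:anti},
\begin{equation}\label{eq:vpair}
 \hdeg(\gamma_{0}b\cdot\gamma_{0}b')
 =(\log q_{v})\langle b,\rho_{0}\gamma_{0}b'\rangle
 =-(\log q_{v})\langle\rho b,\rho b'\rangle .
\end{equation}
We put $B_{v}^{p}=C_{1}^{p-1}/\ker(\gamma\rho)$, with the pairing
\eqref{eq:vpair}.

\begin{lem}\label{lem:fin}
The module $B_{v}$ has the K\"ahler package in degree $n+1$ for $\cK$.
Moreover, $\gamma_{0}$ maps $\ker(\gamma\rho)\subset C_{1}$ into
$\varepsilon A$.
\end{lem}

\begin{proof}
Consider the graded submodules
\[
 Z_{1}=\im\gamma\cap\ker\rho\subset C_{1},\qquad
 Z_{2}=\im\rho\cap\ker\gamma\subset C_{2},\qquad
 E_{j}=\gamma\rho(C_{j}).
\]
By \eqref{eq:anti} we have $E_{2}=\rho\gamma(C_{2})$ and
$E_{j}\subset Z_{j}$ for $j=1,2$. By adjointness, the pairing vanishes
on $Z_{j}$. Put $d_{j}=n+2-j$, and let $\Omega$ be a product of
$d_{j}-2p\ge0$ elements of $\cK$. Then
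\begin{enumerate}
\item[(a)] $\Omega$ is injective on $Z_{j}^{p}$;
\item[(b)] $\Omega\colon E_{j}^{p}\to E_{j}^{d_{j}-p}$ is bijective;
\item[(c)] $\Omega$ is injective on $(Z_{j}/E_{j})^{p}$.
\end{enumerate}
For (a), we may assume that $\Omega$ has at least one factor. An element
of the kernel is then primitive in $C_{j}$ and the form in (HR) vanishes
on it, so it is zero. Statement (b) follows from (a), since the
self-adjointness of $\gamma\rho$ gives
$\dim E_{j}^{p}=\dim E_{j}^{d_{j}-p}$. Statement (c) follows from (a)
and (b).

We claim that
\begin{equation}\label{eq:ddbar}
 Z_{2}=E_{2},\qquad\text{and}\qquad
 \ker(\gamma\rho)=\ker\rho+\im\gamma\ \text{ in }C_{1}.
\end{equation}
Put $Q=\ker(\gamma\rho)/(\ker\rho+\im\gamma)$. The map $\rho$ identifies
$Q$ with $Z_{2}/E_{2}$, and the pairing of $C_{1}$ makes $Q^{p}$ dual to
$(Z_{1}/E_{1})^{n-p}$. Suppose that $Q\ne0$, and let $r$ and $s$ be its
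lowest and highest degrees. Statement (c) for $j=2$ gives $r+s\ge n$.
For $j=1$ it gives $(n-s)+(n-r)\ge n+1$. This contradiction proves
\eqref{eq:ddbar}.

The map $\gamma\rho$ identifies $B_{v}$ with $E_{1}$, so (HL) is
statement (b). For (HR), let $b\in C_{1}^{p-1}$ represent a primitive
element of $B_{v}^{p}$, where now $\Omega$ has $n+1-2p$ factors. Then
$\ell_{0}\Omega\rho b\in Z_{2}=E_{2}$. By (b), there is
$e\in E_{2}^{p-1}$ such that $\rho b-e$ is primitive in $C_{2}$. Since
$E_{2}$ is contained in $\im\rho$ and orthogonal to it,
\[
 (-1)^{p-1}\langle\rho b,\Omega\rho b\rangle
 =(-1)^{p-1}\langle\rho b-e,\Omega(\rho b-e)\rangle\ge0 .
\]
Equality implies $\rho b=e$, and so $\gamma\rho b=0$. In view of the
sign in \eqref{eq:vpair}, this is (HR).

For the last assertion we show that, in $C_{1}$, the pairing between
$(\ker\rho)^{p}$ and $(\ker\rho)^{n-p}$ has rank at most the Betti number
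$b_{2p}(X)$. This can be checked with rational coefficients. Let $Y$ be
the geometric fibre of $\cX$ at $v$, and let $l$ be a prime that is
invertible in $k_{v}$. The Mayer--Vietoris spectral sequence for the
$l$-adic cohomology of $Y$ and its covering by the $V_{i}$ degenerates
at the second page, by purity \cite{Del74}. Hence the cohomology class
of a rational element of $\ker\rho$ is the restriction of a class on
$Y$. The specialization map
$H^{*}(Y,\Q_{l})\to H^{*}(X_{\ov K},\Q_{l})$ is a ring homomorphism, and
its composition with the trace of $X$ is the sum of the traces of the
$V_{i}$ with weights $m_{i}$ \cite[XVIII, 2.9]{SGA4}. Thus our pairing
is computed in the cohomology of $X_{\ov K}$, and the bound follows.

On the subspace $\rho_{0}A$ of $\ker\rho$ we have
$\langle\rho_{0}x,\rho_{0}y\rangle=\deg(xy|_{X})$. By
Definition~\ref{def:strata}\eqref{it:gen}, this pairing already has rank
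$b_{2p}(X)$. Therefore $\ker\rho$ is the sum of $\rho_{0}A$ and of its
own radical, which is $Z_{1}$. By \eqref{eq:ddbar},
$\ker(\gamma\rho)=\rho_{0}A+\im\gamma$. Finally, $\gamma_{0}\gamma=0$
and $\gamma_{0}\rho_{0}x=(\log q_{v})\varepsilon x$.
\end{proof}

Put $H=\CH(X)$. We write $x\mapsto\ov x$ for the surjection $A\to H$ and
$J$ for its kernel. By Definition~\ref{def:strata}\eqref{it:gen} and
Theorem~\ref{thm:mixed}(2), $H$ has the K\"ahler package in degree $n$.
For $x\in J$ the form $\omega(x)$ is exact, so $\varepsilon J=0$. By
\eqref{eq:eps} and Poincar\'e duality, multiplication by $\varepsilon$
identifies $H^{p-1}$ with $\varepsilon A^{p-1}$. Hence the filtration
$\varepsilon A\subset J\subset A$ has, in degree $p$, the successive
quotients
\begin{equation}\label{eq:filt}
 H^{p-1},\qquad B^{p},\qquad H^{p},\qquad\text{where }B=J/\varepsilon A.
\end{equation}
The pairing of $A$ induces one on $B$.

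\begin{lem}\label{lem:B}
The module $B$ has the K\"ahler package in degree $n+1$ for $\cK$, and
the pairing of $A$ is nondegenerate.
\end{lem}

\begin{proof}
Let $\eta\in\cA^{p-1}$ with $dd^{c}\eta=0$. Modulo
$\im\partial+\im\db$, the form $\eta$ is closed, and so by
Definition~\ref{def:strata}\eqref{it:gen} it equals a sum
$\sum c_{j}\omega(x_{j})$ with $c_{j}\in\cA^{0}$ locally constant. Then
$a(\eta)=\sum a(c_{j})x_{j}\in\varepsilon A$. Together with
Lemma~\ref{lem:fin}, this shows that $a$ and the maps $\gamma_{0}$
induce an $A$-linear map
\[
 B_{\infty}\oplus\bigoplus_{v}B_{v}\longrightarrow B .
\]
It is surjective, because a cycle whose class vanishes on $X$ is
rationally equivalent to a vertical one. It preserves the pairings, the
summands being mutually orthogonal. By Lemmas~\ref{lem:arch}
and~\ref{lem:fin} the source has the K\"ahler package, so its pairing is
nondegenerate. Thus the map is an isomorphism.

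Suppose that $x\in A$ is orthogonal to $A$. Pairing with
$\varepsilon A$ shows that $x\in J$. Pairing with $J$ then shows that
$x\in\varepsilon A$, and pairing with $A$ shows that $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $n$. The class $\varepsilon$ is represented by a
positive constant and vanishes on the fibres. So we may enlarge $\cK$
and assume that it is stable under adding $t\varepsilon$ for $t\ge0$.
Let $k=n+1-2p\ge0$, $\ell_{0},\dots,\ell_{k}\in\cK$ and
$\Omega=\ell_{1}\cdots\ell_{k}$.

\emph{Step 1: $\Omega$ is injective on $A^{p}$.} We may assume that
$k\ge1$. Write $\Omega=\Omega'\ell_{k}$, and represent $\ell_{k}$ by a
pair $(\sum a_{D}D,g)$ as in Definition~\ref{def:strata}\eqref{it:eff}.
Let $x\in A^{p}$ with $\Omega x=0$. By \eqref{eq:ind},
\begin{equation}\label{eq:key}
 0=\sum_{D}a_{D}\,(-1)^{p}\,\hdeg(x^{2}\Omega'|_{D})
 +\frac12\int_{X(\C)}g\,(-1)^{p}\,\omega(x)^{2}\wedge\omega(\Omega').
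\end{equation}
The product $\Omega'$ has $n-2p$ factors, and $x|_{D}$ is killed by
$\ell_{k}\Omega'$. If $D$ is vertical, its term is therefore nonnegative
by Definition~\ref{def:strata}\eqref{it:fib}. If $D$ is horizontal and
$n\ge2$, its term is nonnegative by induction, since the strata
contained in $D$ form a system of strata for $D$. If $D$ is horizontal
and $n=1$, then $p=0$ and $\Omega'=\ell_{1}$, and
$\hdeg(\ell_{1}|_{D})\ge0$ by Definition~\ref{def:strata}\eqref{it:eff}.

At every point of $X(\C)$ we have $\omega(\Omega)\wedge\omega(x)=0$. By
Theorem~\ref{thm:mixed}(1), the integrand in \eqref{eq:key} is
nonnegative, and it is positive where $g\neq0$ and $\omega(x)\ne0$.
Outside the divisors $D$, the form $dd^{c}g$ is K\"ahler, so $g$ is
nonzero on a dense set. Hence \eqref{eq:key} forces $\omega(x)=0$.

It follows that $x\in J$. By (HL) for $B$, we have $x=\varepsilon y$
with $y\in H^{p-1}$. Then $\Omega y=0$ in $H$. Since $\ell_{0}\Omega$ is
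injective on $H^{p-1}$, we conclude that $x=0$.

\emph{Step 2: (HL).} The map $\Omega\colon A^{p}\to A^{n+1-p}$ respects
the filtration \eqref{eq:filt} and is bijective on the middle quotient.
Hence its kernel and cokernel are finite-dimensional, and its index is
\[
 (\dim H^{p-1}-\dim H^{n-p})+(\dim H^{p}-\dim H^{n+1-p})=0 .
\]
By Step 1 it is bijective.

\emph{Step 3: reduction of (HR) to finite dimension.} Let
$P\subset A^{p}$ be the kernel of $\ell_{0}\Omega$, with the quadratic
form $q(x)=(-1)^{p}\,\hdeg(x^{2}\Omega)$. By (HL) for $H$,
\begin{equation}\label{eq:HLH}
 \ell_{0}\Omega\colon H^{p-1}\longrightarrow H^{n+1-p}
 \quad\text{is bijective.}
\end{equation}
Hence every primitive element of $B^{p}$ has a unique lift to $P\cap J$.
By Lemma~\ref{lem:B}, $q$ is positive definite on $P\cap J$.

Let $U$ be the orthogonal complement of $P\cap J$ in $P$. We claim that
$P=(P\cap J)\oplus U$. Given $x\in P$, use \eqref{eq:HLH} to find
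$z\in A^{p-1}$ with $\Omega(x-\ell_{0}z)\in J$. By (HL) and
\eqref{eq:lef} for $B$, the image of this element in $B$ is
$\Omega(b_{0}+\ell_{0}b_{1})$ with $b_{0}$ primitive. Let
$x_{0}\in P\cap J$ be the lift of $b_{0}$. Since $\ell_{0}\Omega$ kills
$P\cap J$, the element $x-x_{0}$ is orthogonal to $P\cap J$. This proves
the claim. In particular, $U$ injects into $H^{p}$. It remains to prove
that $q$ is positive definite on $U$.

\emph{Step 4: rescaling.} For $t\ge0$, let $\Omega_{t}$, $P_{t}$ and
$q_{t}$ be the objects obtained on replacing every $\ell_{i}$ by
$\ell_{i}+t\varepsilon$. As $\varepsilon^{2}=0$, we can write
\[
 \Omega_{t}=\Omega+t\varepsilon\Theta,\qquad
 (\ell_{0}+t\varepsilon)\Omega_{t}
 =\ell_{0}\Omega+t\varepsilon(\Omega+\ell_{0}\Theta).
\]
For $x\in P$, use \eqref{eq:HLH} to define $y\in H^{p-1}$ by
$\ell_{0}\Omega y=-(\Omega+\ell_{0}\Theta)\ov x$. Then
$x\mapsto x+t\varepsilon y$ is an isomorphism from $P$ to $P_{t}$, and
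\[
 q_{t}(x+t\varepsilon y)=q(x)+t\,r(\ov x),\qquad
 r(\ov x)=(-1)^{p}\deg\big(2\,\ov x\,y\,\Omega+\ov x^{2}\Theta\big).
\]
Now $H[\varepsilon]/(\varepsilon^{2})$ is the cohomology ring of
$X_{\iota}(\C)\times\P^{1}(\C)$, and the classes
$\ov\ell_{i}+\varepsilon$ are K\"ahler. In this ring
$\ov x+\varepsilon y$ is primitive, and $r(\ov x)$ is the value on it of
the form in (HR). By Theorem~\ref{thm:mixed}(2), $r$ is positive
definite on $U$.

Suppose that $q$ is not positive definite on $U$. Since $U$ is
finite-dimensional, $q+tr$ is degenerate on $U$ for some $t\ge0$. The
form $r$ factors through $H^{p}$, so $U$ and $P\cap J$ are orthogonal
for $q+tr$. Hence $q_{t}$ is degenerate on $P_{t}$. Step 2 applies to
the classes $\ell_{i}+t\varepsilon$, so \eqref{eq:lef} holds for them,
and $q_{t}$ is degenerate on $A^{p}$. By Lemma~\ref{lem:B}, the map
$\Omega_{t}$ is then not injective on $A^{p}$. This contradicts Step 1.
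\end{proof}

\section{Toric schemes and tropical compactifications}

Let $\T$ be a split torus over $S$, with lattice of cocharacters $N$. A
\emph{projective toric scheme} is a normal integral scheme $\cT$,
projective and flat over $S$, with an open embedding
$\T_{K}\subset\cT_{K}$ and an action of $\T$ that extends translation.
Let $\Sigma$ be the fan of $\cT_{K}$. By \cite[\S IV.3]{KKMS} and
\cite[\S4]{BS}, the localization of $\cT$ at a finite place $v$ is given
by a complete polyhedral complex $\Pi_{v}$ in $N_{\R}$ with recession
fan $\rec(\Pi_{v})=\Sigma$. The vertices of $\Pi_{v}$ correspond to the
components of $\cT_{v}$, and $\Pi_{v}=\Sigma$ for almost all $v$.

The scheme $\cT$ is regular exactly when, for every $v$, the fan
$\cc(\Pi_{v})$ of cones over $\Pi_{v}$ is unimodular. Assume this. The
closure of $\cT_{K}\setminus\T_{K}$, together with any fibre, is then
supported on a simple normal crossings divisor. The closures of the
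orbits of $\cT_{K}$ are regular projective toric schemes, and we call
them the \emph{horizontal strata}. The closures of the orbits of
$\cT_{v}$ are smooth projective split toric varieties over $k_{v}$, and
we call them the \emph{vertical strata}. See also
\cite[Chapter~3]{BPS}.

\begin{defn}
A polarization $\ell$ of $\cT$ is \emph{toric} if, for each $\iota$, the
form $\omega(\ell)$ is invariant under the maximal compact subgroup of
$\T_{\iota}(\C)$. Each fixed point $z$ of $\cT_{K}$ extends to a section
$z\colon S\to\cT$, and its height is $h(z)=\hdeg(z^{*}\ell)$. We let
$\mu(\ell)$ be the least of these heights.
\end{defn}

If $\ell$ is nef, all heights are nonnegative and so $\mu(\ell)\ge0$.
This applies, for instance, to the Fubini--Study metric of a projective
embedding of $\cT$ by monomials.

\begin{lem}\label{lem:small}
Let $\ell$ be a toric polarization with $\mu(\ell)\ge0$, and let $\cZ$
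be a horizontal stratum. Then $\ell|_{\cZ}$ is represented by a pair
$(D,g)$, where $g\ge0$ and $D$ is an effective divisor whose components
are strata.
\end{lem}

\begin{proof}
The hypotheses pass to $\cZ$, so we may take $\cZ=\cT$. Write
$\ell=\hc(\ov L)$. Choose a maximal cone $\sigma\in\Sigma$, with fixed
point $z$. Since $L$ is ample, $L_{K}$ has a global section $s$ with
invariant divisor and $s(z)\ne0$.

For a finite place $v$, the divisor of $s$ is described by a piecewise
affine function $g_{v}$ on $\Pi_{v}$. Its multiplicity along the
component of a vertex $u$ is $g_{v}(u)$ times the multiplicity of that
component in $\cT_{v}$. The function $g_{v}$ is convex because $L$ is
ample. On the polyhedron with recession cone $\sigma$, it is constant
and equal to the order $c_{v}$ of $z^{*}s$ at $v$. Hence
$g_{v}\ge c_{v}$ everywhere, and $D=\dv(s)-\sum_{v}c_{v}\cX_{v}$ is
effective.

Fix an embedding $\iota$. Translation by an element of the compact
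torus changes $\log\|s\|$ by a pluriharmonic function on
$\cT_{\iota}(\C)$, that is, by a constant. These constants vanish
because the group is compact. So $-\log\|s\|^{2}$ descends, through the
map $-\log|\cdot|$, to a function $g_{\iota}$ on $N_{\R}$, which is
convex because the curvature is positive. Along any ray whose direction
is interior to $\sigma$, it tends to the finite limit
$c_{\iota}=-\log\|s(z)\|^{2}$. Thus it is non-increasing along such
rays, and $g_{\iota}\ge c_{\iota}$ everywhere.

The pair $(\sum c_{v}v,(c_{\iota}))$ represents $z^{*}\ell$, so its
pullback to $\cT$ is $h(z)\varepsilon$. Therefore
\[
 \ell=\big(D,\,-\log\|s\|^{2}-c_{\iota}\big)+h(z)\varepsilon ,
\]
and $h(z)\varepsilon$ is represented by a nonnegative constant.
\end{proof}

\begin{thm}\label{thm:toric}
Let $\cT$ be a regular projective toric scheme of relative dimension
$n\ge1$. Then $\widehat{\CH}(\cT)_{\R}$ has the K\"ahler package in
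degree $n+1$ for the set of toric polarizations $\ell$ with
$\mu(\ell)\ge0$.
\end{thm}

\begin{proof}
The Chow ring of a smooth projective split toric variety, over any
field, is the cohomology ring of the complex toric variety with the same
fan, and this identification preserves ample classes and degrees
\cite[\S10]{Dan}. By Theorem~\ref{thm:mixed}(2), the horizontal strata
satisfy conditions \eqref{it:gen} and \eqref{it:fib} of
Definition~\ref{def:strata}. They satisfy \eqref{it:eff} by
Lemma~\ref{lem:small}. So Theorem~\ref{thm:main} applies.
\end{proof}

We turn to subvarieties of the torus. Let $\T$ be the standard torus of
$\P^{m}_{S}$. Let $\Lambda\subset\P^{m}_{K}$ be a linear subspace of
dimension $n$ that meets $\T_{K}$, and put $V=\Lambda\cap\T_{K}$. The
complement of any essential hyperplane arrangement over $K$ has this
form. Let $\Gr$ be the Grassmannian of $n$-planes in $\P^{m}_{S}$.

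\begin{defn}
A regular projective toric scheme $\cT$ is \emph{adapted} to $V$ if the
map $\T_{K}\to\Gr$, $t\mapsto t^{-1}\Lambda$, extends to $\cT$. The
closure $\cV$ of $V$ in $\cT$ is then called a \emph{tropical
compactification} of $V$.
\end{defn}

Adapted schemes exist for every $V$. The normalization of the closure of
$\T_{K}$ in $\P^{m}_{S}\times\Gr$ is a projective toric scheme to which
the map extends. It is made regular by star subdivisions, first at rays
in $N_{\R}$ until $\Sigma$ is unimodular, and then in the finitely many
fans $\cc(\Pi_{v})$ that are not yet unimodular.

We use the following form of the Hodge theory of matroids. For powers
of one class it is \cite[Thm.~1.3]{AP}, which extends \cite{AHK}; see
also \cite[Thm.~1.6]{ADH}. The case of products follows by \cite{Cat}.

\begin{thm}\label{thm:AHK}
Let $Z'$ be a smooth quasi-projective split toric variety. Suppose that
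the support of its fan has dimension $e$ and is linearly isomorphic to a
product of a vector space and of Bergman fans of loopless matroids. Then
$\CH(Z')$ has the K\"ahler package in degree $e$ for the classes of
strictly convex piecewise linear functions on the fan.
\end{thm}

The first paragraph of the next proof is the standard argument for
tropical compactifications, as in \cite{Tev}.

\begin{prop}\label{prop:linear}
Let $\cT$ be adapted to $V$, and let $\cZ$ be a horizontal stratum that
meets $\cV$. Then $\cV\cap\cZ$ is an arithmetic variety that satisfies
conditions \eqref{it:gen} and \eqref{it:fib} of
Definition~\ref{def:strata}. Every stratum of codimension one in $\cZ$
meets it in a prime divisor or not at all.
\end{prop}

\begin{proof}
Let $z\mapsto\Lambda_{z}$ be the morphism $\cT\to\Gr$. It satisfies
$\Lambda_{tz}=t^{-1}\Lambda_{z}$. Put
\[
 \cU=\{(z,t)\in\cT\times\T\mid t\in\Lambda_{z}\},\qquad
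 \cW=\{z\in\cT\mid 1\in\Lambda_{z}\}.
\]
The scheme $\cU$ is open in a projective bundle over $\cT$, and
$(z,t)\mapsto(tz,t)$ is an isomorphism $\cU\simeq\cW\times\T$. Hence
$\cW$ is integral. As $\cW\cap\T_{K}=V$, we get $\cW=\cV$. For every
stratum $Z$, the isomorphism restricts to
\begin{equation}\label{eq:U}
 \cU|_{Z}\simeq(\cV\cap Z)\times\T .
\end{equation}
The morphism $\cU\to\cT$ is smooth, and its non-empty fibres are
geometrically integral. So $\cV\cap Z$ is either empty, or regular and
integral of the expected codimension. It follows that $\cV\cap\cZ$ is an
arithmetic variety, that its fibres are supported on simple normal
crossings divisors, and that the last assertion holds.

Now let $Z$ be a vertical stratum or the generic fibre of a horizontal
one, and suppose that $W=\cV\cap Z$ is non-empty. The image $Z'$ of
$\cU|_{Z}$ is an open toric subvariety of $Z$ that contains $W$. The
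tautological line bundle of the projective bundle is trivial on
$\cU|_{Z}$, so $\CH(Z)\to\CH(\cU|_{Z})$ is surjective. Restricting to
$t=1$ in \eqref{eq:U}, we find that $\CH(Z')\to\CH(W)$ is surjective.

Let $O$ be the open orbit of $Z$, and choose a rational point $z\in O$
as its origin. The orbit map $t\mapsto tz$ is a surjective homomorphism
of tori. By \eqref{eq:U}, the multiplication map $O\times W\to Z'$ is
flat and surjective. Thus the support of the fan of $Z'$ is the
tropicalization of $W\cap O$ for the trivial valuation
\cite[Prop.~2.5]{Tev}. The preimage of $W\cap O$ under the orbit map is
$\Lambda_{z}\cap\T$, whose tropicalization is the Bergman fan of the
matroid of $\Lambda_{z}$. This fan is the product of the Bergman fans of
the connected components of the matroid and of the vector space spanned
by the cocharacters that stabilize $\Lambda_{z}$. The kernel of the
orbit map stabilizes $\Lambda_{z}$. Hence the support of the fan of $Z'$
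has the form required in Theorem~\ref{thm:AHK}, with $e=\dim W$.

In particular, $\CH(Z')$ satisfies Poincar\'e duality. The map
$\CH(Z')\to\CH(W)$ is nonzero in degree $e$, because an ample class of
$Z$ has positive degree on $W$. So it is an isomorphism, and $\CH(W)$
has the K\"ahler package for the ample classes of $Z$. This proves
condition \eqref{it:fib}.

Finally, let $Z=\cZ_{K}$ and fix $\iota$. The cycle map of $W$ is
injective, by Poincar\'e duality in $\CH(W)$. The pullback to
$W\times\T$ of a class in $H^{j}(W_{\iota}(\C),\Q)$ has weight $j$, so
it extends to the projective bundle over $Z$
\cite[Cor.~3.2.17]{Del71}. All cohomology of that bundle is algebraic.
Restricting to $t=1$ shows that the cycle map of $W$ is surjective. This
proves condition \eqref{it:gen}.
\end{proof}

\begin{thm}\label{thm:linear}
Let $\cT$ be adapted to $V$, and suppose that $n=\dim V\ge1$. Then
$\widehat{\CH}(\cV)_{\R}$ has the K\"ahler package in degree $n+1$ for
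the restrictions of the toric polarizations $\ell$ of $\cT$ with
$\mu(\ell)\ge0$.
\end{thm}

\begin{proof}
Let $\cS$ consist of the non-empty intersections of $\cV$ with the
horizontal strata. By Proposition~\ref{prop:linear}, conditions
\eqref{it:gen} and \eqref{it:fib} of Definition~\ref{def:strata} hold,
and the pairs of Lemma~\ref{lem:small} restrict to pairs as in condition
\eqref{it:eff}. So Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}\label{rem:metrics}
In Theorems~\ref{thm:toric} and~\ref{thm:linear}, each metric may be
replaced by any smooth metric with K\"ahler curvature and pointwise
smaller or equal norm, invariant or not. This only increases the
functions $g$ of Definition~\ref{def:strata}\eqref{it:eff}. We make no
claim about other arithmetically ample metrics.
\end{rem}

We end with a consequence for heights. Let $\cV$ be as in
Theorem~\ref{thm:linear}; taking $\Lambda=\P^{m}_{K}$ gives $\cV=\cT$.
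Let $\ell$ be any toric polarization of $\cT$. Let $2p\le n$ and
$k=n+1-2p$, and let $u\in\CH^{p}(\cV_{K})$ satisfy $\ell^{k}u=0$. The
class $\ell'=\ell-\mu(\ell)\varepsilon$ has $\mu(\ell')=0$, and it acts
on $B$ as $\ell$ does. By Lemma~\ref{lem:B}, the class $u$ therefore has
a lift $x\in A^{p}$ with $\ell^{k}x\in\varepsilon A$, unique modulo
$\varepsilon A$. The number
\[
 h_{\ell}(u)=\hdeg(x^{2}\ell^{k})
\]
does not depend on the choice of this lift. For $p=0$ and $u=1$, it is
the height of $\cV$.

\begin{cor}\label{cor:height}
If $u\ne0$, then
\[
 \frac{h_{\ell}(u)}{(n+1-2p)\deg(u^{2}\ell^{\,n-2p})}>\mu(\ell).
\]
\end{cor}

\begin{proof}
We have $\ell'^{\,k}x\in\varepsilon A$. By \eqref{eq:HLH} we can change
$x$ by an element of $\varepsilon A$ so that $\ell'^{\,k+1}x=0$. Then
Theorem~\ref{thm:linear} gives
\[
 0<(-1)^{p}\,\hdeg(x^{2}\ell'^{\,k})
 =(-1)^{p}\big(h_{\ell}(u)-k\,\mu(\ell)\deg(u^{2}\ell^{\,k-1})\big).
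\]
We divide by $(-1)^{p}k\deg(u^{2}\ell^{\,k-1})$, which is positive by
(HR) on $\cV_{K}$.
\end{proof}

For $p=0$ and $\cV=\cT$, the corollary recovers Zhang's lower bound for
the normalized height of a variety by the least height of its points
\cite{Zha95}.

\end{document}
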